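\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{On vacuum initial data which are flat outside a set of small volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We approximate every asymptotically Euclidean vacuum initial data set by smooth vacuum data which are Minkowskian outside a set of arbitrarily small volume. The curvature on that set obeys an optimal bound, so that positivity of mass is the only restriction on the volume needed to carry a gravitational field.
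\end{abstract}

\section{Introduction}

Carlotto and Schoen~\cite{CS} discovered that a non-trivial asymptotically Euclidean solution of the vacuum constraint equations can be Minkowskian outside a cone. Chru\'sciel and Delay~\cite{CD} extended the Riemannian case to pairs of metrics and to more general cone-like sets. The problem behind these constructions, posed in~\cite{CS}, is to find how small the set which carries the curvature can be. Positivity of mass bounds its size from below in terms of the decay of the curvature, and Carlotto has asked whether this is the only restriction (see~\cite[Open Problem~3.14]{Carlotto} and the discussion in~\cite{MT}). We show that it is, when size is measured by volume:

\begin{enumerate}
\item The lower bound is attained at every rate of decay of the curvature.
\item If no decay is asked of the curvature, the set can have arbitrarily small \emph{total} volume. The metric and its first derivatives keep their Schwarzschildian decay.
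\item Minkowski spacetime can be replaced by any vacuum spacetime. Several of these can be glued along an arbitrary measurable partition, up to a set of small volume, and they need not be close to each other.
\end{enumerate}

The rates of decay available for gluing in cones have been improved in~\cite{ACR,MT,LL}. The smallest localisation regions that we know of in the literature are the sectors $\{|x'|\le x_n^a\}$, $3/(n+1)<a<1$, of Mao and Tao~\cite{MT}. There the curvature decays as $r^{-p-2}$ with $p=a(n+1)-3$, and the volume grows as $R^{p+2+2(1-a)}$. The lower bound is $R^{p+2}$.

Our main result is Theorem~\ref{Tmain} below. Together with the lower bound, it gives:

\begin{theorem}\label{Tintro}
Let $n\ge3$ and $\epsilon>0$. Let $(M^n,g,k)$ be a smooth vacuum initial data set, asymptotically Euclidean of order $n-2$.
\begin{enumerate}
\item[(i)] There are smooth vacuum data $(\hat g,\hat k)$ on $M$ which are Minkowskian outside a set of volume less than $\epsilon$, with
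\begin{equation}\label{close}
|\hat g-g|+r|\partial(\hat g-g)|+r|\hat k-k|\le\epsilon\, r^{2-n}.
\end{equation}
\item[(ii)] For $\frac{n-2}2<p\le n-2$ there are smooth vacuum data satisfying \eqref{close} and $|\partial^2\hat g|+|\partial\hat k|=O(r^{-p-2})$ which are Minkowskian outside a set $U$ with
$$|U\cap\{r\le R\}|=O(R^{p+2}).$$
\item[(iii)] The exponent $p+2$ is optimal. If vacuum data with non-zero energy satisfy $|\hat g-\delta|+r|\partial\hat g|+r^2|\partial^2\hat g|+r|\hat k|=O(r^{-p})$ and are Minkowskian outside $U$, then $|U\cap\{r\le R\}|\ge cR^{p+2}$ for some $c>0$ and all large $R$.
\end{enumerate}
If $k=0$ one can take $\hat k=0$, so that $\hat g$ is scalar-flat everywhere, and flat outside the set in question.
\end{theorem}

By \eqref{close}, the new energy-momentum is as close as desired to the original one. Part (iii) is the observation of~\cite{CS} mentioned above.

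Theorem~\ref{Tintro} is deduced in Section~\ref{Sappl}. There we also construct $C^{1,\beta}$ solutions of positive mass which are flat almost everywhere. We further show that, if the metric is required to \emph{equal} $\delta$ in a fixed chart off the exceptional set and to tend to $\delta$ at infinity, then the critical volume growth is $R^2$ in every dimension.

The proof rests on two facts. First, the curvature of vacuum data at a point is a sum of curvatures of plane waves. In a small ball each wave can be compressed into thin parallel walls, which leaves flat cells between them (Lemma~\ref{Llam}). Second, the failure of the constraints after this operation can be reduced to finitely many charges per ball, of \emph{third} order in the radius (Lemma~\ref{Lcell}). This is small enough to be compensated in advance by a slight change of the original data.

Compression into walls is the lamination procedure of convex integration (cf., e.g., \cite{MS}), and our statements are in the spirit of Alberti's Lusin theorem for gradients~\cite{Alberti}. B\"ar and Hanke~\cite{BH} constructed $C^{1,1}$ metrics of constant curvature on an open dense set; there no equation has to hold on the remainder. Solving the constraints modulo charges goes back to~\cite{Corvino,CorvinoSchoen,CD03}, and we follow~\cite{MT,MOT} in using operators of Bogovski\u{\i} type for this purpose.

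\section{Definitions, notations and conventions}\label{Sdef}

Throughout, $n\ge3$, and $\alpha\in(0,1)$ is fixed. \emph{Data} are pairs $u=(g,k)$, with $g$ a Riemannian metric and $k$ a symmetric two-tensor. We set
\begin{align*}
\cR(u)&=\big(R_{ijlm}+k_{il}k_{jm}-k_{im}k_{jl}\,,\ \nabla_ik_{jl}-\nabla_jk_{il}\big),\\
\Phi(u)&=\big(R(g)-|k|^2+(\tr k)^2\,,\ \nabla^jk_{ij}-\nabla_i\tr k\big).
\end{align*}
Thus $\cR$ collects the Gauss and Codazzi tensors, and $\Phi$ their traces. A pair consisting of a function and a one-form will be called a \emph{source}. The data are \emph{vacuum} if $\Phi(u)=0$. A \emph{KID} is an element of the kernel of the adjoint of the linearisation of $\Phi$.

We say that $u$ is \emph{modelled on} a spacetime $\cN$ near a point if, on a neighbourhood of that point, $u$ is induced by a spacelike embedding into $\cN$. When $\cN$ is Minkowski spacetime we say that $u$ is \emph{Minkowskian}; then $\cR(u)=0$.

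Unless stated otherwise, $M$ is a connected manifold in which the complement of a compact set is identified with the exterior of a ball in $\R^n$. We fix a metric $b$ equal to $\delta$ there, and a smooth function $r\ge1$ equal to $|x|$ there. Volumes $|U|$, pointwise norms and derivatives $\partial$ on $M$ refer to $b$. For $v=(h,\kappa)$ we write
$$|v|_2=|\partial^2h|+|\partial\kappa| .$$
We denote by $\cX^{m,\beta}_\tau$ the usual weighted version of $C^{m,\beta}\times C^{m-1,\beta}$, in which $h=O(r^{-\tau})$, $\kappa=O(r^{-\tau-1})$, and each derivative improves the decay by one power. Smooth data are \emph{asymptotically Euclidean} (AE) of order $\tau>0$ if $u-(b,0)\in\cX^{2,\alpha}_\tau$.

On the unit ball $B\subset\R^n$, the symbol $\|\cdot\|$ is the $C^{2,\alpha}\times C^{1,\alpha}$ norm for data and the $C^\alpha$ norm for sources. Data on a coordinate ball of radius $\ell$ are rescaled to $B$ by
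$$u_\ell(z)=\big(g_{ij}(\ell z),\,\ell k_{ij}(\ell z)\big),\qquad\text{so that}\qquad \Phi(u_\ell)(z)=\ell^2\,\Phi(u)(\ell z).$$
Sources are rescaled by the last rule.

Let $\cR'$ and $P$ be the linearisations of $\cR$ and $\Phi$ at $u_\delta=(\delta,0)$. With $\tilde h=h-(\tr h)\delta$ we have
$$P(h,\kappa)=(\partial_i\partial_j\tilde h_{ij}\,,\ \partial_j\tilde\kappa_{ij}).$$
The KIDs of $u_\delta$ are the pairs $\xi=(N,Y)$ with $N$ affine and $Y$ a Euclidean Killing field. Let $\xi_1,\dots,\xi_d$ be the standard basis, and put $\langle\xi,\varphi\rangle=\int(N\varphi_0+Y^i\varphi_i)$. A \emph{dual family} consists of smooth compactly supported sources $e_a$ with $\langle\xi_a,e_{a'}\rangle=\delta_{aa'}$. Dual families exist with support in any non-empty open set.

Perturbing the plane $z\mapsto(0,z)$ in Minkowski spacetime by $X=(X^0,X^i)$ changes the induced data, to first order, by
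$$\cL X=(\partial_iX_j+\partial_jX_i\,,\ \partial_i\partial_jX^0).$$
By the Saint-Venant and Poincar\'e lemmas, a polynomial $w$ with $\cR'(w)=0$ is of the form $\cL X$, with $X$ a polynomial depending linearly on $w$.

All our constructions have a Riemannian version. It is obtained by deleting $k$, $\kappa$, $Y$, $X^0$ and the momentum constraint, and by taking for $\cN$ a scalar-flat Riemannian manifold. This proves the statements concerning $k=0$.

\section{Localisation in sets of small volume}\label{Smain}

Let $\Omega\subset M$ be open and connected. As in~\cite{CD}, we assume that $\Omega$ is invariant under scaling at large distances: for some large $R_0$,
$$\Omega\cap\{r>R_0\}=\{\lambda x:\ \lambda>1,\ x\in\Omega_S\},$$
where $\Omega_S$ is a non-empty connected open subset of the sphere $\{r=R_0\}$. Examples are $M$ itself, the exterior of a large ball, and a cone. Set $R_j=2^jR_0$ and
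$$A_0=\{r\le R_1\},\qquad A_j=\{R_j<r\le R_{j+1}\}\quad(j\ge1).$$

\begin{theorem}\label{Tmain}
Let $u$ be AE of order $\tau>0$ and vacuum on $\Omega$. Let $\epsilon,\beta\in(0,1)$, and let $\vt_j\in(0,1)$, $j\ge0$, be any sequence. There exist smooth data $\hat u$, vacuum on $\Omega$ and equal to $u$ outside $\Omega$, and a closed set $Z\subset\Omega$, such that:
\begin{enumerate}
\item[(i)] $\hat u$ is Minkowskian near every point of $Z$, and
$$|(\Omega\setminus Z)\cap A_j|\le\vt_j\,|\Omega\cap A_j|\,;$$
\item[(ii)] $\|\hat u-u\|_{\cX^{1,\beta}_{n-2}}\le\epsilon$\,;
\item[(iii)] $|\hat u-u|_2\le C\vt_j^{-1}\big(|\cR(u)|+\epsilon r^{-n}\big)$ on $A_j$.
\end{enumerate}
The constant $C$ depends only upon $n$ and upon the constant of equivalence of $g$ and $b$. If $k=0$ one can take $\hat k=0$.
\end{theorem}

\begin{remark}
No smallness of $u$, and no absence of KIDs, is assumed. The data outside $\Omega$ may contain matter or black holes, and are left untouched.
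\end{remark}

\begin{remark}\label{Rlimits}
The set $Z$ is produced by the construction and is not prescribed. It consists of many small cells, so the flatness it provides in the evolution is short-lived. We claim no decay for derivatives beyond those in (iii), nor for the H\"older seminorms of the latter, which are included in the function spaces of~\cite{CS}.
\end{remark}

The theorem is obtained by iterating the following statement. A \emph{truncated cone} is a set $\{|x|>R,\ |x/|x|-e|<\eta\}$, where $|e|=1$ and $\eta>0$.

\begin{proposition}\label{Pstep}
Let $\cO$ be a connected open set containing a truncated cone, and let $u$ be AE and vacuum on $\cO$. Let $W$ be open, with compact closure in $\cO$. For all $\vt,\epsilon,\beta\in(0,1)$ there exist smooth $v_1$, $v_2$ and a set $Z\subset W$ such that $\hat u=u+v_1+v_2$ is vacuum on $\cO$ and Minkowskian near $Z$, and:
\begin{enumerate}
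\item[(a)] $Z$ is a finite union of disjoint compact sets, each convex in some coordinate ball, and $|W\setminus Z|\le\vt|W|$;
\item[(b)] $v_1$ is supported in $\cO$, and $\|v_1\|_{\cX^{2,\alpha}_{n-2}}\le\epsilon$;
\item[(c)] $v_2$ is supported in $W$, with $\|v_2\|_{\cX^{1,\beta}_{n-2}}\le\epsilon$ and $|v_2|_2\le C\vt^{-1}|\cR(u)|+\epsilon$.
\end{enumerate}
Here $C$ is as in Theorem~\ref{Tmain}.
\end{proposition}

We begin with the linearised problem in a ball.

\begin{lemma}\label{Llam}
Let $0<\vt<1/10$. There exist an open set $Z^+\subset\{|z|<1-\vt\}$ with finitely many components, and a finite disjoint union $Z_*\subset Z^+$ of compact convex sets, such that $B\setminus Z_*$ is connected, $|B\setminus Z_*|\le C_n\vt$, and the following holds.

Let $w_0=(h_0,\kappa_0)$ be homogeneous polynomials of degrees two and one with $Pw_0=0$. Then there exist $w\in C_c^\infty(B)$ and a field $X$, polynomial on each component of $Z^+$, both depending linearly on $w_0$, such that
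\begin{equation}\label{lam}
Pw=0,\qquad w_0+w=\cL X\ \text{ on }Z^+,\qquad |w|_2\le C_n\vt^{-1}|\cR'(w_0)| .
\end{equation}
\end{lemma}

\begin{proof}
The constant tensor $\cR'(w_0)$ lies in the space $\mathcal V$ of pairs $(G,H)$ of the following kind. The tensor $G$ is an algebraic curvature tensor with zero scalar curvature. The tensor $H_{ijl}=-H_{jil}$ is trace-free and has zero cyclic sum.

For a unit vector $\nu$ and a symmetric trace-free matrix $S$ with $S\nu=0$, consider the plane waves
\begin{equation}\label{waves}
\big(\tfrac12(\nu\cdot z)^2S,\,0\big),\qquad\big(0,\,(\nu\cdot z)S\big).
\end{equation}
Their linearised curvatures are $(-\frac12\Pi,0)$ and $(0,\nu_iS_{jl}-\nu_jS_{il})$, where
$$\Pi_{ijlm}=\nu_i\nu_lS_{jm}+\nu_j\nu_mS_{il}-\nu_i\nu_mS_{jl}-\nu_j\nu_lS_{im}.$$
We claim that these span $\mathcal V$. Let $(G,H)\in\mathcal V$ be orthogonal to all of them. Then all planes containing a given line have the same $G$-sectional curvature. Since any two planes meet some third plane in lines, $G$ has constant curvature, so $G=0$. Likewise $H(\nu,e,e)$ does not depend upon the unit vector $e\perp\nu$, and it vanishes because $H$ is trace-free. Hence $H(\cdot,e,e)=0$ for all $e$. Thus $H$ is totally antisymmetric, and the cyclic identity gives $H=0$.

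Fix waves $w_s$ of the form \eqref{waves}, with parameters $(\nu_s,S_s)$, whose curvatures form a basis of $\mathcal V$. Then
$$\cR'(w_0)=\sum_st_s\,\cR'(w_s),\qquad|t_s|\le C_n|\cR'(w_0)|.$$
Let $0\le\rho\le1/\vt$ be a smooth $1$-periodic function of mean one, vanishing where $\dist(\cdot,\mathbb Z)\ge\vt$. Let $\gamma$ be periodic with $\gamma''''=\rho-1$. Let $\chi\in C_c^\infty(B)$ satisfy $0\le\chi\le1$, with $\chi=1$ for $|z|\le1-\vt$.

For any function $f$, the tensor $T_s[f]_{jm}=\partial_i\partial_l(f\,\Pi_{ijlm})$, built from $(\nu_s,S_s)$, is symmetric and divergence-free. If $f$ depends only upon $\nu_s\cdot z$, it equals $f''S_s$. According to the type of $w_s$, let $\omega_s=(h,0)$ or $\omega_s=(0,\kappa)$, where
$$\tilde h=T_s\big[\lambda^{-4}\chi\,\gamma(\lambda\,\nu_s\cdot z)\big],\qquad\tilde\kappa=T_s\big[\lambda^{-3}\chi\,\gamma'(\lambda\,\nu_s\cdot z)\big].$$
Set $w=\sum t_s\omega_s$. Then $Pw=0$. The terms of $|\omega_s|_2$ in which $\chi$ is differentiated are $O(\lambda^{-1})$, and the remaining ones are at most $C_n/\vt$. We fix $\lambda=\lambda(\vt)\ge1$ so large that the estimate in \eqref{lam} holds.

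For $|z|<1-\vt$ we have
$$\cR'(w_0+w)=\sum_st_s\,\rho(\lambda\,\nu_s\cdot z)\,\cR'(w_s).$$
Define
\begin{align*}
Z^+&=\{|z|<1-\vt,\ \dist(\lambda\,\nu_s\cdot z,\mathbb Z)>\vt\text{ for all }s\},\\
Z_*&=\{|z|\le1-2\vt,\ \dist(\lambda\,\nu_s\cdot z,\mathbb Z)\ge2\vt\text{ for all }s\}.
\end{align*}
Both sets have finitely many components, all convex. On each component of $Z^+$ the tensor $w_0+w$ is a polynomial with $\cR'(w_0+w)=0$, which provides $X$. Finally, $B\setminus Z_*$ is the union of a spherical shell and of slabs which meet that shell. It is therefore connected, and its volume is at most $C_n\vt$.
\end{proof}

From now on $e_a$ is a dual family supported in $\{1-\vt<|z|<1\}$. Geodesic balls of $g$ will be rescaled to $B$ using normal coordinates of $g$.

\begin{lemma}\label{Lcell}
Let $u$ be smooth and vacuum near a compact set $K$. Let $\cN$ be a vacuum spacetime, and fix $\vt$ as above. There exist $\sigma_0,C_*>0$ with the following property.

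Let $B(p,\ell)\subset K$ be a geodesic ball of $g$ with $\ell\le\sigma_0$. Let $u'$ be smooth data at distance at most $\sigma\le\sigma_0$ from $u$ in $C^{2,\alpha}\times C^{1,\alpha}$, such that $\Phi(u'_\ell)$ is a linear combination of the $e_a$. Then there exist smooth data $\hat u_\ell$ on $B$, equal to $u'_\ell$ near $\partial B$ and modelled on the rescaled $\cN$ near $Z_*$, such that
\begin{gather}
\Phi(\hat u_\ell)=\Phi(u'_\ell)-\sum c'_ae_a,\qquad|c'|\le C_*\ell^3,\label{charge}\\
\|\hat u_\ell-u'_\ell-\ell^2w\|\le C_*\ell^2(\sigma+\ell^\alpha).\label{cellest}
\end{gather}
The vector $c'$ depends continuously on $u'$. The tensor $w$ is given by Lemma~\ref{Llam} for a polynomial $w_0$ which is independent of $u'$ and bounded uniformly in $p$. If $\cN$ is Minkowski spacetime, then $\cR'(w_0)=\cR(u)(p)$.
\end{lemma}

\begin{proof}
Write $\varsigma=\sigma+\ell^\alpha$. The symbols $O(\cdot)$ refer to $\|\cdot\|$, with constants depending only upon $u$, $K$, $\cN$ and $\vt$.

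Fix normal coordinates $y$ at a point of $\cN$. With $g'$, $k'$ and the Christoffel symbols $\Gamma'$ of $g'$ evaluated at $p$, consider the map into $\cN$
$$\iota(x)=\Big(\tfrac12k'_{ij}x^ix^j,\ (g')^{1/2}\big(x+\tfrac12\Gamma'(x,x)\big)\Big).$$
It induces vacuum data $\bar u$. At $p$, the metric of $\bar u$ has the same one-jet as $g'$, and its extrinsic curvature equals $k'$.

Let $w_0$ be the Taylor polynomial of $u-\bar u$ at $p$, of degrees two and one, in the special case $u'=u$. The operators $\cR$ and $\Phi$ are quasilinear, so in that case we have at $p$
$$\cR'(w_0)=\cR(u)-\cR(\bar u),\qquad Pw_0=\Phi(u)-\Phi(\bar u)=0 .$$
For general $u'$, the Taylor polynomial of $u'-\bar u$ is $w_0+O(\sigma)$. Therefore
\begin{equation}\label{taylor}
u'_\ell=\bar u_\ell+\ell^2w_0+O(\ell^2\varsigma).
\end{equation}

Let $w$ and $X$ be given by Lemma~\ref{Llam}. In the coordinates $y/\ell$, the rescaled metric of $\cN$ is the Minkowski metric up to $O(\ell^2)$, and $\iota$ becomes
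$$\iota_\ell(z)=\ell^{-1}\iota(\ell z)=(0,z)+O(\sigma+\ell).$$
Both estimates hold with any fixed number of derivatives. By \eqref{lam} and \eqref{taylor}, the data $u^X$ induced on $Z^+$ by $\iota_\ell+\ell^2X$ thus satisfy
$$u^X=\bar u_\ell+\ell^2\cL X+O(\ell^2\varsigma)=u'_\ell+\ell^2w+O(\ell^2\varsigma).$$
Fix $\zeta\in C_c^\infty(Z^+)$ equal to one near $Z_*$, and set
$$u_1=(1-\zeta)(u'_\ell+\ell^2w)+\zeta u^X=u'_\ell+\ell^2w+O(\ell^2\varsigma).$$

Consider the source $\varphi=\Phi(u'_\ell)-\Phi(u_1)$. Near $\partial B$ we have $u_1=u'_\ell$, and near $Z_*$ both data are vacuum. So $\varphi$ is supported in a fixed compact subset of the connected open set $D=B\setminus Z_*$. Since $Pw=0$ and $u'_\ell=u_\delta+O(\sigma+\ell)$, we have $\varphi=O(\ell^2\varsigma)$. For $\sigma_0$ small, Proposition~\ref{Plocal} below provides a smooth $v=O(\ell^2\varsigma)$, compactly supported in $D$, such that $\hat u_\ell=u_1+v$ satisfies the equation in \eqref{charge}. This gives \eqref{cellest} and the continuity of $c'$.

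It remains to improve the resulting bound $c'=O(\ell^2\varsigma)$ to $O(\ell^3)$. Let $P_0$ be the linearisation of $\Phi$ at the constant data $(g'(p),0)$, from which $u'_\ell$ differs by $O(\ell)$ only. The tensor $V=\hat u_\ell-u'_\ell$ is compactly supported and $O(\ell^2)$, and so
$$-\sum c'_ae_a=\Phi(u'_\ell+V)-\Phi(u'_\ell)=P_0V+O(\ell^3).$$
The constant data are flat, and their KIDs have a basis $\xi'_a=\xi_a+O(\sigma)$. These KIDs annihilate $P_0V$, while the matrix $\langle\xi'_a,e_{a'}\rangle$ is close to the identity. Hence $|c'|\le C_*\ell^3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pstep}]
After rescaling $\vt$, it suffices to treat $\vt<1/10$, with $C\vt$ in place of $\vt$ in (a). We use Lemma~\ref{Lcell} with $K=\overline W$ and with $\cN$ equal to Minkowski spacetime.

Let $\ell>0$ be small. By Vitali's covering theorem, there are finitely many disjoint closed geodesic balls in $W$, with centres $p_q$ and radii $\ell_q\le\ell$, which cover $W$ up to a volume $\vt|W|$. Let $Z$ be the union of the copies of $Z_*$ in these balls. Then (a) holds.

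Consider the compact convex set
$$\mathcal C=\{c=(c_q):\ c_q\in\R^d,\ |c_q|\le C_*\ell_q^3\}.$$
For $c\in\mathcal C$, let $f(c)$ be the source which vanishes outside the balls and whose rescaling in the $q$-th ball is $\sum_ac_{q,a}e_a$. The $q$-th piece has $C^\alpha$ norm $O(\ell_q^{3-2-\alpha})$, and the pieces have disjoint supports. Thus
$$\|f(c)\|_{C^\alpha}=O(\ell^{1-\alpha}),$$
\emph{independently of the number of balls}. Proposition~\ref{Pglobal} below gives a smooth $v_1(c)$, supported in $\cO$ and continuous in $c$, with
$$\Phi(u+v_1(c))=\Phi(u)+f(c),\qquad\|v_1(c)\|_{\cX^{2,\alpha}_{n-2}}=O(\ell^{1-\alpha}).$$

For $\ell$ small, Lemma~\ref{Lcell} applies in every ball to $u'=u+v_1(c)$, with $\sigma=O(\ell^{1-\alpha})$. We obtain smooth data $\hat u(c)$, Minkowskian near $Z$, such that on $\cO$
$$\Phi(\hat u(c))=f(c)-f(c'(c)).$$
By \eqref{charge}, $c\mapsto c'(c)$ is a continuous map of $\mathcal C$ into itself. Brouwer's theorem gives a fixed point, and the corresponding $\hat u$ is vacuum on $\cO$.

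Statement (b) holds for $\ell$ small. By \eqref{cellest} and \eqref{lam}, the tensor $v_2=\hat u-u'$ satisfies, in the $q$-th ball,
$$|v_2|_2\le C\vt^{-1}|\cR(u)(p_q)|+o(1)\qquad(\ell\to0),$$
uniformly in $q$. Its $C^{1,\beta}\times C^{0,\beta}$ norm is $O(\ell^{1-\beta})$. As $\cR(u)$ is uniformly continuous on $\overline W$, (c) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
Let $\cO_0=\Omega$, and $\cO_j=\Omega\cap\{r>R_j\}$ for $j\ge1$. These sets are connected and contain truncated cones. Choose open sets $W_j$ with compact closure in the interior of $\Omega\cap A_j$, such that
$$|(\Omega\cap A_j)\setminus W_j|\le\tfrac12\vt_j|\Omega\cap A_j| .$$
For $j=0,1,2,\dots$, apply Proposition~\ref{Pstep} to the data obtained so far, with $\cO_j$, $W_j$, $\vt_j/2$ and $\epsilon_j=\epsilon'2^{-j}R_{j+1}^{-n}$. After each step the data are again AE.

For $j\ge1$, step $j$ changes nothing in $\{r\le R_j\}$. So the cells created earlier remain Minkowskian, and the sum of the corrections is locally finite. The result is smooth, is vacuum on $\Omega$, and satisfies (i).

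Before step $j$, only corrections of type $v_1$ have reached $W_j$. They have changed $\cR(u)$ there by $O(\epsilon'r^{-n})$. Statements (ii) and (iii) now follow from (b) and (c) if $\epsilon'$ is small enough.
\end{proof}

\section{Beyond flat cells and Euclidean ends}\label{Sbeyond}

Lemma~\ref{Lcell} allows any vacuum model, and the model can change from one ball to the next. This leads to a gluing theorem with no conditions on the geometries being glued, or on the shape of the regions.

\begin{theorem}\label{Tmodels}
Under the hypotheses of Theorem~\ref{Tmain}, let $\Omega=\Omega_1\cup\dots\cup\Omega_m$ be a measurable partition. Let $\cN_1,\dots,\cN_m$ be any vacuum spacetimes of dimension $n+1$.

Then there exist smooth data $\hat u$, vacuum on $\Omega$ and equal to $u$ outside $\Omega$, and a measurable set $Z\subset\Omega$, such that $\hat u$ is modelled on $\cN_i$ near every point of $Z\cap\Omega_i$. The volume bound in (i) and the estimate (ii) of Theorem~\ref{Tmain} hold.

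If $k=0$, and the $\cN_i$ are instead scalar-flat Riemannian $n$-manifolds, the same holds with $\hat k=0$ and with $\hat g$ locally isometric to $\cN_i$.
\end{theorem}

\begin{proof}
In the proof of Proposition~\ref{Pstep}, use only balls in which some $\Omega_i$ occupies a fraction at least $1-\vt$ of the volume. By Lebesgue's density theorem these still form a Vitali cover of almost all of $W$. In such a ball, apply Lemma~\ref{Lcell} with $\cN_i$, and retain in $Z$ only the points of $\Omega_i$. This costs a further volume of at most $\vt|W|$. The rest of the argument is unchanged, except that the bounds on $|\cdot|_2$ are dropped.
\end{proof}

The asymptotic end served only to dispose of finitely many charges. In the absence of KIDs it is not needed:

\begin{theorem}\label{Tcompact}
Let $\Omega$ be a relatively compact connected open subset of any manifold, for instance a whole closed manifold. Let $u$ be smooth data which are vacuum and have no KIDs on $\Omega$.

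For all $\vt,\epsilon,\beta\in(0,1)$ there exist smooth data $\hat u$, vacuum on $\Omega$, which are Minkowskian on $\Omega$ outside a set of volume at most $\vt|\Omega|$. The difference $\hat u-u$ is compactly supported in $\Omega$, has $C^{1,\beta}\times C^{0,\beta}$ norm at most $\epsilon$, and satisfies $|\hat u-u|_2\le C\vt^{-1}|\cR(u)|+\epsilon$.
\end{theorem}

\begin{proof}
Take $b=g$ and $\cO=\Omega$, and choose $W$ with $|\Omega\setminus W|\le\vt|\Omega|/2$. Repeat the proof of Proposition~\ref{Pstep} with $\vt/2$, using case (B) of Proposition~\ref{Pglobal}.
\end{proof}

\begin{remark}
In the Riemannian version only static potentials have to be excluded. On a closed scalar-flat manifold these exist only if the metric is Ricci-flat~\cite{FM}. So every other scalar-flat metric on a closed manifold is a $C^{1,\beta}$ limit of smooth scalar-flat metrics which are flat outside sets of volume tending to zero.
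\end{remark}

\section{Solving the constraints with controlled support}\label{Ssolve}

We need the following facts~\cite[Section~3]{CM}. Let $D'\subset\R^n$ be a bounded domain, star-shaped with respect to a ball, and let $\theta$ be a smooth function of integral one supported in that ball. Then the Bogovski\u{\i} operator $T$ is a pseudodifferential operator with symbol in $S^{-1}_{1,0}$. It maps functions supported in $\overline{D'}$ to vector fields supported in $\overline{D'}$, and
\begin{equation}\label{bog}
\partial_i(Tf)^i=f-\theta\textstyle\int f .
\end{equation}
In particular $T$ gains one derivative in H\"older spaces. In dimension three, operators like the next one are constructed in~\cite{MOT}.

\begin{lemma}\label{Llin}
Let $D\subset B$ be open and connected, let $F\subset D$ be compact, and let $e_a$ be a dual family supported in $D$. There exist a compact set $F'$ with $F\subset F'\subset D$, and a pseudodifferential operator $\cS$ with kernel compactly supported in $D\times D$, with the following properties. It has order $-2$ on the first component of a source and order $-1$ on the second. For every $C^\alpha$ source $\varphi$ supported in $F'$, the tensor $\cS\varphi$ is supported in $F'$ and
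$$P\cS\varphi=\varphi-\sum\langle\xi_a,\varphi\rangle e_a .$$
\end{lemma}

\begin{proof}
Let $F'\subset D$ be the closure of a smooth connected domain $D'$ containing $F$ and the supports of the $e_a$. Cover $F'$ by finitely many open sets whose intersections with $D'$ are star-shaped with respect to balls. Add the corresponding operators, using a partition of unity. Since $D'$ is connected, the differences of the various functions $\theta$ are divergences of fields in $C_c^\infty(D')$. After a smoothing correction of finite rank we therefore obtain an operator $T$ with the above properties for $D'$. We multiply it on both sides by a function in $C_c^\infty(D)$ equal to one near $F'$.

Subtracting $\sum\langle\xi_a,\varphi\rangle e_a$, we may assume that $\varphi$ is orthogonal to all $\xi_a$. Then $T\varphi_0$ has zero integral. Applying $T$ to its components and symmetrising gives $\tilde h$ with $\partial_i\partial_j\tilde h_{ij}=\varphi_0$.

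Next, $t_{ij}=(T\varphi_i)^j$ solves $\partial_jt_{ij}=\varphi_i$. Orthogonality to rotations shows that $t_{[ij]}$ has zero integral. So $t_{[ij]}=\partial_ls_{ijl}$, where $s_{ijl}=(Tt_{[ij]})^l$ is antisymmetric in $i,j$. The symmetric tensor
$$\tilde\kappa_{ij}=t_{(ij)}+\partial_l(s_{ilj}+s_{jli})$$
then satisfies $\partial_j\tilde\kappa_{ij}=\varphi_i$. We set $\cS\varphi=(h,\kappa)$.
\end{proof}

\begin{proposition}\label{Plocal}
Let $D$, $F$, $F'$ and $e_a$ be as in Lemma~\ref{Llin}. There exist $\epsilon_0,C>0$ with the following property. Suppose that $\|u-u_\delta\|\le\epsilon_0$, and that $\varphi$ is supported in $F$ with $\|\varphi\|\le\epsilon_0$. Then there exist $v$ supported in $F'$ and $c\in\R^d$ such that
\begin{gather}
\Phi(u+v)=\Phi(u)+\varphi-\sum c_ae_a,\qquad\|v\|\le C\|\varphi\|,\nonumber\\
|c_a-\langle\xi_a,\varphi\rangle|\le C\big(\|u-u_\delta\|+\|\varphi\|\big)\|\varphi\| .\label{mom}
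\end{gather}
The pair $(v,c)$ is a smooth function of $(u,\varphi)$ in these norms. If $u$ and $\varphi$ are smooth, so is $v$.
\end{proposition}

\begin{proof}
Let $\cQ(u,v)=\Phi(u+v)-\Phi(u)-Pv$. This vanishes outside the support of $v$, and for small arguments
$$\|\cQ(u,v)-\cQ(u,v')\|\le C\big(\|u-u_\delta\|+\|v\|+\|v'\|\big)\|v-v'\| .$$
For $\epsilon_0$ small, the map
\begin{equation}\label{fix}
\psi\mapsto\varphi-\cQ(u,\cS\psi)
\end{equation}
is thus a contraction of the ball of radius $4\epsilon_0$ in $C^\alpha(\R^n)$. It preserves the sources supported in $F'$. Its fixed point $\psi$ is therefore supported in $F'$, satisfies $\|\psi\|\le2\|\varphi\|$, and depends smoothly on $(u,\varphi)$. Then $v=\cS\psi$ and $c_a=\langle\xi_a,\psi\rangle$ have the stated properties.

For the regularity we use the parameter trick of~\cite{Angenent}. Denote translation by a small vector $y$ with a superscript $y$, and let $\cS^y$ be the conjugate of $\cS$ by this translation. Since $\Phi$ commutes with translations, $\psi^y$ is the unique fixed point, in the same ball, of \eqref{fix} with $(u,\varphi,\cS)$ replaced by $(u^y,\varphi^y,\cS^y)$. The symbol of $\cS^y$ is the translate of that of $\cS$, so $\cS^y$ is smooth in $y$ in operator norm. If $u$ and $\varphi$ are smooth, the implicit function theorem shows that $y\mapsto\psi^y\in C^\alpha$ is smooth. Hence $\psi$ and $v$ are smooth.
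\end{proof}

\begin{proposition}\label{Pglobal}
Let $u$ be smooth data, let $\cO$ be open and connected, and let $K\subset\cO$ be compact. Assume that either
\begin{enumerate}
\item[(A)] $u$ is AE and $\cO$ contains a truncated cone, or
\item[(B)] $u$ has no KIDs on $\cO$.
\end{enumerate}
Then for every smooth source $f$ supported in $K$, with $\|f\|_{C^\alpha}$ small enough, there exists a smooth $v$ supported in $\cO$ such that
$$\Phi(u+v)=\Phi(u)+f,\qquad\|v\|_{\cX^{2,\alpha}_{n-2}}\le C\|f\|_{C^\alpha}.$$
In case (B), $v$ is supported in a fixed compact set and the weights are omitted. On compact sets, $v\in C^{2,\alpha}\times C^{1,\alpha}$ depends continuously on $f\in C^\alpha$.
\end{proposition}

\begin{proof}
We use Proposition~\ref{Plocal} with $D=B$, $F=\{|z|\le1/2\}$, and a dual family supported in $\{|z|<1/10\}$. Call a coordinate ball in $\cO$ \emph{good} if the rescaled $u$ is within $\epsilon_0/2$ of $u_\delta$. In a good ball we can make the following \emph{move}, starting from any data close to $u$. Given a small \emph{pending} source $\varphi$ supported in the inner half of the ball, we change the data so that $\Phi$ increases by $\varphi-\varphi'$. The new pending source $\varphi'=\sum c_ae_a$ is supported in the inner tenth.

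Fix $p_*\in\cO$ and a compact connected subset of $\cO$ containing $K$ and $p_*$. For small $\varrho$, all geodesic balls of radius $\varrho$ centred in this set are good. Let $B_*$ be the one centred at $p_*$. Split $f$, by a partition of unity, into pieces supported in the inner halves of such balls. Join each centre to $p_*$ by a finite chain of centres, with steps at most $\varrho/10$. Move each piece along its chain until it lies in the inner half of $B_*$. Then add up the pending sources, and make a last move in $B_*$.

After this fixed finite number of moves, $\Phi$ has increased by $f-\sum c_ae^*_a$, where $e_a^*$ is the dual family of $B_*$. Both $c$ and the change of the data are $O(\|f\|_{C^\alpha})$. They depend smoothly on $f$ and on the starting data.

\medskip\noindent\emph{Case (A).} Take for $p_*$ a point $x_0$ far out on the axis of the cone. For a small fixed $\eta$, consider the Euclidean balls with centres $x_j=(1+\eta/10)^jx_0$ and radii $\eta r_j$, where $r_j=|x_j|$. They lie in $\cO$, are good, and have bounded overlap. The inner tenth of each lies in the inner half of the next. We may assume that $B_*$ lies in the inner half of the first one.

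We continue the moves along this infinite chain. Let $\varphi_j$ be the source pending on entering the $j$-th ball. In the asymptotic coordinates, let $m^0_j$ and $m^1_j$ be its pairings with the constant and with the linear $\xi_a$, and set
$$\mu_j=|m^0_j|+r_j^{-1}|m^1_j| .$$
For $j\ge1$ the source $\varphi_j$ is a combination of the dual family of the previous ball. Its rescaled norm is therefore comparable to $r_j^{2-n}\mu_j$, and this also bounds the rescaled size of the $j$-th correction. As long as the $\mu_i$ with $i\le j$ are small, the $j$-th move is possible, and \eqref{mom} gives
$$\mu_{j+1}\le\big(1+C(r_j^{-\tau}+r_j^{2-n})\big)\mu_j .$$
The product of these factors converges. By induction, all moves are possible and $\mu_j\le C\|f\|_{C^\alpha}$ for all $j$. The sum of the corrections is locally finite and has the required decay. The pending source leaves every compact set, so the equation holds everywhere.

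\medskip\noindent\emph{Case (B).} KIDs on a connected set are determined by their one-jet at a point. Exhausting $\cO$, we thus find a connected open set $\cO'\supset K$, with compact closure in $\cO$, on which there are no KIDs. Set up the finite construction for $\overline{\cO'}$ in place of $K$, with $B_*\subset\cO'$. Choose the partition of unity so that sources supported in the inner tenth of $B_*$ are affected only by the last move.

For small $w\in C_c^\infty(\cO')$, start from the data $u+w$ and the pending source $f+\Phi(u)-\Phi(u+w)$. We arrive at data with
$$\Phi=\Phi(u)+f-\sum c_a(w,f)\,e^*_a .$$
Since $c$ vanishes when the pending source does, its derivative at the origin is of the form $(w,f)\mapsto\Lambda(f-P_uw)$. Here $P_u$ is the linearisation of $\Phi$ at $u$, and $\Lambda$ is a bounded linear map into $\R^d$. By \eqref{mom}, the vectors $\Lambda e^*_a$ form a basis if $\varrho$ is small.

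Suppose that $w\mapsto\Lambda P_uw$ were not onto. Then a non-trivial combination of the components of $\Lambda$ would be a non-zero distribution on $\cO'$ annihilated by $P_u^*$. As $P_u^*$ is overdetermined elliptic, this would be a KID, a contradiction. So we can restrict $w$ to a $d$-dimensional space on which $\Lambda P_u$ is invertible, and solve $c(w,f)=0$ by the implicit function theorem.
\end{proof}

\section{Applications}\label{Sappl}

We first recall the lower bound of~\cite{CS}, in a form which needs no decay of second derivatives. Let $\chi_R=\chi(|x|/R)$, where $\chi$ is a fixed cut-off function equal to one near $[0,1]$ and supported in $[0,2)$. Suppose that the data are vacuum at large distances, with
\begin{equation}\label{C1}
|g-\delta|+r|\partial g|+r|k|=O(r^{-p}),\qquad p>\tfrac{n-2}2 .
\end{equation}
With $h=g-\delta$, the ADM energy $E$ is then given by
\begin{equation}\label{adm}
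2(n-1)|S^{n-1}|\,E=-\lim_{R\to\infty}\int\partial_i\chi_R\,\partial_j\tilde h_{ij}\,dx .
\end{equation}

\begin{proposition}\label{Plower}
If such data are Minkowskian outside $U$, then for some $c_n>0$
$$\liminf_{R\to\infty}\int_{U\cap\{R<r<2R\}}|\Ric(g)|\,dx\ge c_n|E| .$$
\end{proposition}

\begin{proof}
Extend $h$ smoothly to $\R^n$. The Einstein tensor $G$ differs from its linearisation $G'$ by terms $O(|\partial h|^2)$ and by derivatives of terms $O(|h||\partial h|)$. Moreover $\partial_jG'_{ij}=0$ and $\tr G'=-\frac{n-2}2\partial_i\partial_j\tilde h_{ij}$. Integrating by parts,
$$\int G_{ij}x^i\partial_j\chi_R\,dx=-\frac{n-2}2\int\partial_i\chi_R\,\partial_j\tilde h_{ij}\,dx+O(R^{n-2-2p}).$$
Outside $U$ the Gauss equation gives $G=O(|k|^2)$, which contributes $O(R^{n-2-2p})$ to the left-hand side. The claim follows from \eqref{adm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tintro}]
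We apply Theorem~\ref{Tmain} with $\Omega=M$, noting that $\cR(u)=O(r^{-n})$. For (i), choose the $\vt_j$ so that $\sum\vt_j|A_j|<\epsilon$. For (ii), choose $\vt_j=\frac12R_j^{p+2-n}$. Part (iii) is immediate from Proposition~\ref{Plower}.
\end{proof}

More generally, Proposition~\ref{Plower} shows that, for data of order $n-2$ with $E\ne0$, the bound $Cr^{-n}/\vt_j$ of Theorem~\ref{Tmain} is optimal up to the constant, for every sequence $\vt_j$.

One can also start from the data of~\cite[Theorem~1]{MT}, which are of order $n-2$ and equal $u_\delta$ outside a narrow cone, and take for $\Omega$ a slightly larger cone. The resulting data are trivial outside that cone, and Minkowskian inside it except on a set of arbitrarily small volume.

If smoothness is relaxed, the exceptional set can be made negligible:

\begin{theorem}\label{Tae}
Let $u$ be AE and vacuum on $M$, and let $\epsilon,\beta_0\in(0,1)$. There exists a distributional solution $\hat u$ of the vacuum constraints which is smooth and Minkowskian on an open set of full measure. It satisfies $\hat u-u\in\cX^{1,\beta}_{n-2}$ for all $\beta<1$, with norm at most $\epsilon$ when $\beta=\beta_0$.
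\end{theorem}

\begin{proof}
Let $\cO_1=M$. At step $m$, apply Proposition~\ref{Pstep} to the current data on $\cO_m$, with $\beta_m=\max(\beta_0,1-1/m)$ and with a small multiple of $2^{-m}\epsilon$. Choose $W$ and $\vt$ so that the resulting set $Z_m$ covers $\cO_m\cap\{r<m\}$ up to a volume $2^{-m}$. Set $\cO_{m+1}=\cO_m\setminus Z_m$. By (a), this set is again connected and contains a truncated cone.

Later steps do not change the data on $Z_m$, and the interiors of the $Z_m$ cover almost all of $M$. The corrections are summable in every $\cX^{1,\beta}_{n-2}$ with $\beta<1$. Written in divergence form, the constraints involve only $g$, $\partial g$ and $k$, so they pass to the limit.
\end{proof}

When $E\neq0$ and $\epsilon$ is small, $\beta=1$ is impossible. Indeed, $\cR(\hat u)$ would then be a locally bounded tensor vanishing almost everywhere, and the proof of Proposition~\ref{Plower} would give zero energy.

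We turn finally to the form of localisation used in~\cite{CS,CD,MT}, where the metric equals $\delta$ in a given chart off the exceptional set. For cones this set has volume growth $R^n$. For the sectors of~\cite{MT} the exponent exceeds $(4n-2)/(n+1)$, which is at least $5/2$. The critical exponent turns out to be $2$.

\begin{theorem}\label{Tchart}
\begin{enumerate}
\item[(i)] Let $g$ be a scalar-flat metric on $\R^n$, AE of order $n-2$. Let $\omega\ge1$ be any non-decreasing unbounded function. There exists a smooth scalar-flat metric $g^*$ on $\R^n$ which tends to $\delta$ at infinity and satisfies
$$|\{g^*\ne\delta\}\cap\{|x|\le R\}|=O\big(\omega(R)R^2\big).$$
It is isometric to a metric $\hat g$ satisfying \eqref{close}, with $\epsilon$ as small as desired.
\item[(ii)] Let $g$ be scalar-flat and satisfy \eqref{C1} in some chart, with $E\ne0$. Let $g^*$ be its expression in any other chart at infinity in which $g^*\to\delta$. Then
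$$R^{-2}\,|\{g^*\ne\delta\}\cap\{|x|\le R\}|\to\infty .$$
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $\hat g$ and $Z$ be given by Theorem~\ref{Tmain}, with $\Omega=\R^n$ and $\vt_j=\min(1/10,\omega(R_j)R_j^{2-n})$. Around each interior point $p$ of $Z\cap A_j$ there is an isometry $\phi$ of $\hat g$ into Euclidean space, with $\phi(p)=p$ and $d\phi(p)=\hat g(p)^{1/2}$. On small Euclidean balls around $p$ we have $|d\phi-\mathrm{id}|\le CR_j^{2-n}$. Choose finitely many disjoint such balls, covering $Z\cap A_j$ up to a volume $\vt_j|A_j|$.

In each ball, of radius $\ell$ say, set $\Theta=\mathrm{id}+\zeta(\phi-\mathrm{id})$. Here $\zeta$ is compactly supported in the ball, equals one on the concentric ball of radius $(1-\vt_j)\ell$, and satisfies $|\partial\zeta|\le2/(\vt_j\ell)$. Then
$$|d\Theta-\mathrm{id}|\le CR_j^{2-n}/\vt_j\to0 .$$
Doing this for all large $j$, and extending by the identity, defines a diffeomorphism $\Theta$ which preserves each ball. The metric $g^*=\Theta_*\hat g$ tends to $\delta$, and equals $\delta$ on the images of the inner balls. The remainder of $A_j$ has volume at most $C\vt_jR_j^n\le C\omega(R_j)R_j^2$. Summing over $j$ gives the claim.

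(ii) We work in the first chart, with $h=g-\delta$. Let $\Theta$ be the transition map, which we may assume to preserve orientation, and set $e=g^*\circ\Theta-\delta$. Then
$$d\Theta^Td\Theta=\delta+h+O(|e|),\qquad\text{so}\qquad\dist(d\Theta,SO(n))=O(|h|+|e|).$$
Let $A=\{R<r<2R\}$. The rigidity estimate of~\cite[Theorem~3.1]{FJM} gives a rotation $J$ with
$$\|d\Theta-J\|_{L^2(A)}\le C\|\dist(d\Theta,SO(n))\|_{L^2(A)},$$
where $C$ is independent of $R$ by scaling. With $X=J^{-1}\Theta-\mathrm{id}$ we have
$$h_{ij}=\partial_iX_j+\partial_jX_i+O(|e|+|dX|^2).$$
Integrate this against $\partial_i\partial_j\chi_R-\delta_{ij}\Delta\chi_R$, which is divergence-free, supported in $A$, and $O(R^{-2})$. The terms linear in $X$ drop out, and \eqref{adm} yields
$$|E|\le CR^{-2}\int_A(|e|+|h|^2)\,dx+o(1)=CR^{-2}\int_A|e|\,dx+o(1).$$
Since $e\to0$, it follows that $R^{-2}|A\cap\{e\ne0\}|\to\infty$. The radial coordinates of the two charts are both asymptotic to the distance from a fixed point, and the Jacobian of $\Theta$ tends to one. This proves the claim.
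\end{proof}

\begin{thebibliography}{99}

\bibitem{Alberti} G.~Alberti, \emph{A Lusin type theorem for gradients}, J. Funct. Anal. \textbf{100} (1991), 110--118.

\bibitem{Angenent} S.B.~Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990), 91--107.

\bibitem{ACR} S.~Aretakis, S.~Czimek and I.~Rodnianski, \emph{The characteristic gluing problem for the Einstein equations and applications}, arXiv:2107.02441.

\bibitem{BH} C.~B\"ar and B.~Hanke, \emph{Local flexibility for open partial differential relations}, Comm. Pure Appl. Math. \textbf{75} (2022), 1377--1415.

\bibitem{Carlotto} A.~Carlotto, \emph{The general relativistic constraint equations}, Living Rev. Relativ. \textbf{24} (2021), article~2.

\bibitem{CS} A.~Carlotto and R.~Schoen, \emph{Localizing solutions of the Einstein constraint equations}, Invent. Math. \textbf{205} (2016), 559--615.

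\bibitem{CD03} P.T.~Chru\'sciel and E.~Delay, \emph{On mapping properties of the general relativistic constraints operator in weighted function spaces, with applications}, M\'em. Soc. Math. France \textbf{94} (2003).

\bibitem{CD} P.T.~Chru\'sciel and E.~Delay, \emph{On Carlotto-Schoen-type scalar-curvature gluings}, arXiv:1611.00893.

\bibitem{Corvino} J.~Corvino, \emph{Scalar curvature deformation and a gluing construction for the Einstein constraint equations}, Comm. Math. Phys. \textbf{214} (2000), 137--189.

\bibitem{CorvinoSchoen} J.~Corvino and R.~Schoen, \emph{On the asymptotics for the vacuum Einstein constraint equations}, J. Differential Geom. \textbf{73} (2006), 185--217.

\bibitem{CM} M.~Costabel and A.~McIntosh, \emph{On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains}, Math. Z. \textbf{265} (2010), 297--320.

\bibitem{FM} A.E.~Fischer and J.E.~Marsden, \emph{Deformations of the scalar curvature}, Duke Math. J. \textbf{42} (1975), 519--547.

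\bibitem{FJM} G.~Friesecke, R.D.~James and S.~M\"uller, \emph{A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity}, Comm. Pure Appl. Math. \textbf{55} (2002), 1461--1506.

\bibitem{LL} B.~Le Floch and P.G.~LeFloch, \emph{The seeds and silhouettes of optimal gravitational shielding}, arXiv:2610.39262.

\bibitem{MOT} Y.~Mao, S.-J.~Oh and Z.~Tao, \emph{Initial data gluing in the asymptotically flat regime via solution operators with prescribed support properties}, arXiv:2308.13031.

\bibitem{MT} Y.~Mao and Z.~Tao, \emph{Localized initial data for Einstein equations}, arXiv:2210.09437.

\bibitem{MS} S.~M\"uller and V.~\v{S}ver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. \textbf{157} (2003), 715--742.

\end{thebibliography}

\end{document}
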